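\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem*{ex}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}

\title[Chaos in integrable systems]{Chaos in integrable systems:\\ From subsystems to sets of positive measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every diffeomorphism of a closed manifold is the restriction of the time-one map of a smooth Liouville integrable system to an invariant submanifold. The system can be placed on any symplectic manifold of large enough dimension. This answers a question of Bolsinov and Jovanovi\'c. We also construct systems whose integrals are independent on an open dense set and which have a positive Lyapunov exponent on a set of almost full volume. In particular, integrability in this sense is compatible with positive Liouville entropy. Both phenomena occur for geodesic flows of reversible Finsler metrics arbitrarily close to the round metric of a sphere. The systems live on bundles with arbitrary monodromy, and their Liouville tori are turned back before they can see it.
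\end{abstract}
\maketitle

\section{Introduction}

The Liouville theorem describes an integrable system on the set where its integrals are independent. It gives no information on the complement, the \emph{singular set}. Building on an example of Butler \cite{Bu1}, Bolsinov and Taimanov \cite{BT1} found a geodesic flow with smooth commuting integrals whose singular set contains an Anosov automorphism of the torus. Further examples appear in \cite{BT2,Bu2}. This phenomenon belongs to the smooth category: Chen and Jiang \cite{CJ} and Liu, Liu and Zhang \cite{LLZ} have recently proved that analytically integrable geodesic flows have zero topological entropy.

The chaotic subsystems in \cite{BT1,BT2,Bu2} come from automorphisms of tori, and they occupy sets of measure zero. Bolsinov and Jovanovi\'c asked whether an \emph{arbitrary} dynamical system can be included as a subsystem in an integrable Hamiltonian system of higher dimension \cite[Question 4.3]{BJ2}. The question is most meaningful when the energy levels are compact, since otherwise integrals may come from the escape of trajectories to infinity, as in \cite{KT}.

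In this article we answer this question affirmatively. Every diffeomorphism of a closed manifold occurs inside an integrable system on any symplectic manifold of large dimension, closed or not, with integrals that are independent almost everywhere. We then show that the chaotic part need not be small. With the usual requirement that the integrals be independent on an open dense set \cite{BJ1,BT1}, it can fill all but an arbitrarily small proportion of the volume. We know of no earlier integrable system with compact energy levels and positive Liouville entropy. Both results pass to Finsler perturbations of round spheres. Burago and Ivanov \cite{BI} constructed such perturbations with positive Liouville entropy, and ours are integrable in addition.

Our use of flat cut-offs follows the work of Cardona and Miranda \cite{CM} on $b$-symplectic and folded symplectic manifolds. They show that the monodromy of the critical mapping torus governs which integrable systems extend from a leaf. When the leaf is a surface and the monodromy is periodic, they produce integrals by averaging and complete them with flat cut-offs. In our setting, monodromy constrains the integrals only along tori that go around the mapping torus. If no Liouville torus does so, the monodromy can be arbitrary, and it is then seen by the singular set alone. To make that set large we use a folded symplectic surface whose fold sends trajectories back the way they came.

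The cut-off argument is due to Brailov and was developed in \cite{BJ1}. The first example below is built on Butler's nilmanifold \cite{Bu1}. Cancellation by mirror symmetry goes back to Wilson's plugs \cite{Wi}, and the passage to Finsler metrics follows Katok \cite{Ka1}.

\textbf{Organization of this article:} Section 2 collects the tools for gluing integrals and for suspending symplectomorphisms. Section 3 gives two examples which already answer the question in its basic form (Propositions \ref{prop:nil} and \ref{prop:flow}). In Section 4 we construct the folded system. In Section 5 we transplant these models to arbitrary symplectic manifolds and prove the main results (Theorems \ref{thm:universal} and \ref{thm:measure}). Section 6 deals with geodesic flows (Theorem \ref{thm:finsler}).

\section{Preliminaries}

All objects are $C^\infty$. Hamiltonian vector fields are defined by $\iota_{X_f}\omega=-df$.

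\subsection{Basics on Liouville integrability}

\begin{defi}
A Hamiltonian $H$ on $(M^{2n},\omega)$ is \textbf{Liouville integrable} if there are functions $f_1,\dots,f_n$ which Poisson commute with each other and with $H$ and are independent on an open dense set. It is \textbf{integrable almost everywhere} if this set can be taken of full measure.
\end{defi}

We will build integrals from semilocal data.

\begin{defi}
Let $h:M^{2n}\to\R^a$ be a map. A \textbf{Liouville chart} for $h$ is an open set $U\subset M$ together with a proper map $F:U\to V$, where $V\subset\R^n$ is open, such that:
\begin{enumerate}
\item the components of $F$ Poisson commute;
\item they are independent almost everywhere on $U$;
\item $h|_U=\bar h\circ F$ for some smooth map $\bar h$ on $V$.
\end{enumerate}
A \textbf{Liouville atlas} is a countable family of pairwise disjoint Liouville charts with dense union. It is \textbf{full} if the union has full measure.
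\end{defi}

An atlas for $h$ is also an atlas for any smooth function of $h$. It restricts to an atlas on $h^{-1}(\Pi)$ for every open set $\Pi\subset\R^a$. The product of two atlases is an atlas.

\begin{ex}
A Darboux ball $\{|y|<\rho\}\subset(\R^2)^n$ is a Liouville chart for $|y|^2$, with $F=(|y_1|^2,\dots,|y_n|^2)$ and $V=\{\sum v_i<\rho^2\}$. By the Vitali covering theorem, every symplectic manifold is a countable disjoint union of Darboux balls up to a null set. Hence a constant function always has a full Liouville atlas.
\end{ex}

The following lemma is a version of \cite[Theorem 1.2]{BJ1}.

\begin{lemma}\label{lem:glue}
A function $H$ with a Liouville atlas is Liouville integrable. If the atlas is full, then $H$ is integrable almost everywhere.
\end{lemma}

\begin{proof}
For each chart $F:U\to V$, cover $V$ up to a null set by countably many disjoint closed balls. For such a ball $B$, with centre $c$ and radius $\rho$, put
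$$\Phi_B(v)=e^{-1/(\rho^2-|v-c|^2)}\,(v-c)$$
in the interior of $B$, and $\Phi_B=0$ elsewhere. The Jacobian of $\Phi_B$ is analytic in the interior and does not vanish at $c$, so it is nonzero almost everywhere on $B$.

Since $F$ is proper, $\Phi_B\circ F$ has compact support in $U$, and it extends by zero to $M$. Enumerate all these maps, over all charts, as $g_1,g_2,\dots$. Their supports are pairwise disjoint. Choose $\epsilon_k>0$ so that $\epsilon_kg_k$ has $C^k$ norm at most $2^{-k}$. Then $f=\sum\epsilon_kg_k:M\to\R^n$ is smooth. Its components commute with each other and with $H$, because this holds for every partial sum.

The preimage of a null set under a submersion is null. Therefore $df$ has rank $n$ on an open subset of full measure in each chart.
\end{proof}

\subsection{Basics on suspensions}

Let $W$ and $Y$ be symplectic manifolds, let $x:W\to\R/\Z$ be a map, and let $\psi$ be a symplectomorphism of $Y$. Put $\widetilde W=\{(w,t)\in W\times\R : x(w)=t \bmod 1\}$ and
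$$W_\psi=(\widetilde W\times Y)\big/\,(w,t+1,y)\sim(w,t,\psi(y)).$$
This is a symplectic manifold which fibres over $W$ with fibre $Y$. We identify functions on $W$ with their pullbacks. The flow of such a function $H$ lifts to $\widetilde W\times Y$ as the product of its flow on $\widetilde W$ and the identity. Thus \emph{along a trajectory on which $x$ makes $k$ turns, the fibre is transformed by $\psi^k$}.

Suppose that $Y=\R^{2j}$ and that $\psi$ is supported in the closed unit ball. Fix a proper function $\chi$ on $[0,\infty)$ which vanishes on $[0,1]$ and has $\chi'>0$ on $(1,\infty)$. Then $\varrho=\chi(|y|^2)$ is a well defined function on $W_\psi$.

\begin{lemma}\label{lem:susp}
Let $h:W\to\R^a$ be proper. Assume that $h$ has a Liouville atlas on each chart of which $x$ lifts to a real valued function.
\begin{enumerate}
\item For any $Y$ and $\psi$, the map $h$ has a Liouville atlas on $W_\psi$.
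\item If $Y=\R^{2j}$ and $\psi$ is supported in the closed unit ball, then $(h,\varrho)$ is proper and has a Liouville atlas on $W_\psi$. If $W$ is exact and its tangent bundle is symplectically trivial, the same is true of $W_\psi$.
\end{enumerate}
These atlases are full if the given one is.
\end{lemma}

\begin{proof}
A lift of $x$ over a chart $U$ identifies the preimage of $U$ symplectically with $U\times Y$. For (1), multiply $U$ by an atlas of Darboux balls in $Y$. For (2), multiply it by the single chart $Y$ with the functions $|y_1|^2,\dots,|y_j|^2$. Properness of $(h,\varrho)$ is clear.

A point $y_0$ outside the closed unit ball defines a symplectic section $W\to W_\psi$ with trivial normal bundle. This section is a homotopy equivalence, because the fibre is contractible. Exactness and triviality of the tangent bundle can therefore be checked along it.
\end{proof}

\section{Motivating examples}

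\subsection{The Heisenberg nilmanifold}\label{ssec:nil}

Let $Q$ be the quotient of $\R\times\T^2$ by the map $(x,q_1,q_2)\mapsto(x+1,q_1,q_2+q_1)$, and let $W=T^*Q$. Since $Q$ is parallelizable, $TW$ is trivial. On the momenta $(p,p_1,p_2)$ the generator acts by $p_1\mapsto p_1-p_2$. Hence
$$H=\tfrac12\left(p^2+(p_1+xp_2)^2+p_2^2-1\right)$$
is a proper function on $W$.

When $p_2\neq0$, the variable $x$ oscillates around $-p_1/p_2$, and the generator increases this number by one. So the set
$$\{\,p_2\ne0,\ 0<-p_1/p_2<1\,\}\subset T^*(\R\times\T^2)$$
projects injectively onto an open subset of $W$ of full measure. With $F=(H,p_1,p_2)$ it is a Liouville chart for $H$, and $x$ lifts on it.

On the other hand, the trajectory given by $p=1$ and $p_1=p_2=q_1=q_2=0$ is closed of period one. It lies in $\{H=0\}$, and $x$ makes one turn along it. Lemmas \ref{lem:glue} and \ref{lem:susp} now give the following.

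\begin{prop}\label{prop:nil}
Let $\psi$ be any symplectomorphism of a closed symplectic manifold $Y$. Then $H$ is proper and integrable almost everywhere on $W_\psi$, which has dimension $\dim Y+6$. Its time-one map preserves a fibre of $W_\psi\to W$ and acts on it as $\psi$.
\end{prop}

If $Y$ and $\psi$ are real-analytic, then so are $W_\psi$ and $H$.

\subsection{Vector fields}

The suspension of the time-one map of a flow is the product of that flow with a rotation of the circle. So the construction above includes flows only up to this extra circle. The circle can be removed if the energy levels are allowed to be non-compact. The trajectories in the Liouville charts remain bounded.

\begin{prop}\label{prop:flow}
Every vector field $Z$ on a closed manifold $N$ is the restriction to an invariant submanifold of a Hamiltonian vector field which is integrable almost everywhere.
\end{prop}

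\begin{proof}
Let $G=\langle p,Z\rangle$ on $T^*N$. On $T^*N\times\R^2\times T^*S^1$, with the additional forms $da\wedge db$ and $ds\wedge d\sigma$, consider
$$H=\tfrac12\left((G+sb+1)^2+a^2\right).$$
The submanifold $\{p=0,\ a=b=s=\sigma=0\}\cong N$ is invariant, and $X_H$ restricts to $Z$ on it.

On $\{s\neq0\}$ the flow of $aG/s$ is complete and preserves $a$, $s$ and $G$. Its time-one map $\Psi$ satisfies $\Psi^*b=b+G/s$. Hence $H=\Psi^*H_0$, where $H_0=\frac12((sb+1)^2+a^2)$. The map $(H_0,s)$ makes $\{s\ne0\}\subset\R^2\times T^*S^1$ a Liouville chart for $H_0$. Multiplying it by Darboux balls in $T^*N$ and pulling back by $\Psi$, we obtain a full atlas for $H$.
\end{proof}

In both examples the prescribed dynamics sits on the zero set of an integral, $p_2$ or $s$. We would like to replace this integral by a function that vanishes on a large Cantor set, while keeping the energy levels compact. The next section achieves this with a fold whose size is a parameter.

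\section{Construction of a folded system}

\subsection{A family of folds}

Let $\Sigma_+$ and $\Sigma_-$ be two copies of $\T^2\setminus\{0\}$, where $\T^2=\R^2/\Z^2$. Glue them to the neck $(-\frac12,\frac12)\times S^1$ by identifying $(u,\gamma)$, for $\pm u>0$, with the point $u^2e^{i\gamma}\in\Sigma_\pm$. The result is a closed orientable surface $\Sigma=\Sigma_+\cup C\cup\Sigma_-$ of genus two, where $C=\{u=0\}$.

Fix a function $b:[0,\infty)\to[0,1]$ with $b(0)=1$ which vanishes on $[\frac18,\infty)$. Fix $r_0\in(0,\frac18)$ with $r_0|b'|<1$. For $0\le r\le r_0$ define $\pi_r:\Sigma\to\T^2$ to be the tautological map outside the neck and
$$\pi_r(u,\gamma)=\left(u^2+r\,b(u^2)\right)e^{i\gamma}$$
on the neck.

For $r>0$ the map $\pi_r$ sends each sheet $\Sigma_\pm$ diffeomorphically onto the complement of the closed disc of radius $r$, and it sends $C$ onto the boundary of this disc. The pullback of the area form of $\T^2$ is a folded symplectic form with fold $C$. For $r=0$ the fold collapses to a point, and $d\pi_0=0$ along $C$.

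Let $\widehat\Sigma\to\Sigma$ be the $\Z^2$-cover obtained by pulling back $\R^2\to\T^2$ under $\pi_0$. The maps $\pi_r$ lift to proper equivariant maps $\hat\pi_r:\widehat\Sigma\to\R^2$ which depend smoothly on $r$. The image of $\hat\pi_r$ is the complement of the open discs $D_k$ of radius $r$ centred at the points $k\in\Z^2$.

\subsection{The phase space}

Choose an area form $\omega_\Sigma$ of total area one. Let $S\to\Sigma$ be a principal circle bundle with a connection form $\eta$ such that $d\eta=\omega_\Sigma$, and let $\widehat S$ be its pullback to $\widehat\Sigma$. Consider
$$\widehat W=\widehat S\times\R_{>0}\times T^*\T^3\times T^*S^1$$
with the symplectic form $d\lambda$, where
$$\lambda=I_0\,\eta+J\,d\theta_0+I_1\,d\theta_1+I_2\,d\theta_2+s\,d\sigma .$$
Write $I=(I_1,I_2)$, and let $z\in\widehat\Sigma$ denote the base point. An element $l\in\Z^2$ acts on $\widehat W$ by the deck transformation of $\widehat S$ together with
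$$J\mapsto J+I\cdot l,\qquad \theta_i\mapsto\theta_i-l_i\theta_0\quad(i=1,2).$$
This action preserves $\lambda$. So $W=\widehat W/\Z^2$ is an exact symplectic manifold of dimension $12$.

Let $\mathcal C\subset\R$ be any closed nowhere dense set, and choose a smooth function $r:\R\to[0,r_0]$ with zero set $\mathcal C$. Put
$$\xi=I\cdot\hat\pi_{r(s)}(z),\qquad H=J-\xi .$$
The function $H$ is invariant, so it descends to $W$. The map
$$h=(H,\log I_0,I_1,I_2,s):W\to\R^5$$
is proper. Finally, let $x:W\to\R/\Z$ be the first coordinate of $\pi_0(z)$.

\begin{prop}\label{prop:fold}
The following hold.
\begin{enumerate}
\item The tangent bundle of $W$ is symplectically trivial.
\item The map $h$ has a Liouville atlas on each chart of which $x$ lifts.
\item For almost every point of $\{s\in\mathcal C\}$, a real lift of $x$ along the trajectory of $H$ satisfies $\lim_{t\to\infty}x(t)/t\neq0$.
\end{enumerate}
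\end{prop}

\begin{proof}
(1) The bundle $TW$ is the sum of a trivial bundle, the pullback of $T\Sigma$, and the flat bundle tangent to the factor $T^*\T^3$. The pullback of $T\Sigma$ to $S$ is trivial, since its Chern class is a multiple of the Euler class of $S$. The holonomy $\Z^2\to Sp(6,\R)$ of the flat bundle extends to a homomorphism on $\R^2$. Composing this extension with $\hat\pi_0$ gives a trivialization.

(2) On $\widehat W$ consider
$$F=(J,I_0,I_1,I_2,s,\xi).$$
The first five components generate an action of $\T^5$ which moves only the angles and preserves $\xi$. So the six components commute, and $h$ is a function of them.

Suppose that $r(s)>0$ and $I\neq0$. The values of $I$ and $\xi$ determine the line $\{v\in\R^2: I\cdot v=\xi\}$, which we orient by $(-I_2,I_1)$. For $k\in\Z^2\setminus\{0\}$, let $V_k\subset\R^6$ be the set of values with $I_0>0$, $r(s)>0$ and $I\ne0$ for which:
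\begin{itemize}
\item the line meets the open discs $D_0$ and $D_k$;
\item after leaving $\overline D_0$, the first closed disc that it meets is $\overline D_k$.
\end{itemize}
These conditions are open. Call the closed segment of the line from $\partial D_0$ to $\partial D_k$ the \emph{chord}. It varies continuously on $V_k$. Let $\widehat U_k$ be the set of points of $F^{-1}(V_k)$ such that $\hat\pi_{r(s)}(z)$ lies on the chord.

The preimage of a chord in $\widehat\Sigma$ is a closed curve. It runs along the chord on one sheet, crosses the fold, and returns along the same chord on the other sheet. The set $\widehat U_k$ is open, also at points of the fold, because the chord meets both circles transversally. The map $F:\widehat U_k\to V_k$ is proper, since $\hat\pi_r$ is proper and the angles range over a torus. It is a submersion away from the fold. Thus $\widehat U_k$ is a Liouville chart for $h$.

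A point of the plane lies on at most one chord with a given direction joining two consecutive discs. Hence the translates $l\cdot\widehat U_k$, for all $k$ and $l$, are pairwise disjoint. It follows that the sets $\widehat U_k$ project injectively onto pairwise disjoint charts $U_k\subset W$, and $x$ lifts on each of them.

If $r(s)>0$ and the slope of $I$ is irrational, then every half-line orthogonal to $I$ meets one of the discs. Only countably many such lines are tangent to a disc. Therefore $\bigcup U_k$ has full measure in $\{s\notin\mathcal C\}$, and this set is open and dense.

(3) The functions $I_0$, $I$ and $s$ are conserved. Fix their values, with $s\in\mathcal C$ and $I$ of irrational slope. Let $\vartheta_1,\vartheta_2$ be the pullbacks under $\pi_0$ of the coordinate $1$-forms of $\T^2$. The flow of $H$ projects to the flow of the vector field $Z$ on $\Sigma$ given by
$$I_0\,\iota_Z\omega_\Sigma=I_1\vartheta_1+I_2\vartheta_2 .$$
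This field preserves $\omega_\Sigma$. It vanishes exactly on $C$, so both sheets are invariant.

On each sheet the orbits of $Z$ are the leaves of an irrational linear foliation of the punctured torus. An invariant measurable subset is a union of leaves, and hence is null or has full measure. So $Z$ is ergodic on each sheet. Since $\vartheta_1(Z)\,\omega_\Sigma=\vartheta_1\wedge\iota_Z\omega_\Sigma$, we have
$$\left|\int_{\Sigma_\pm}\vartheta_1(Z)\,\omega_\Sigma\right|=\frac{|I_2|}{I_0}\left|\int_{\Sigma_\pm}\vartheta_1\wedge\vartheta_2\right|=\frac{|I_2|}{I_0}\neq0 .$$
As $\dot x=\vartheta_1(Z)$, the claim follows from the Birkhoff ergodic theorem and Fubini's theorem.
\end{proof}

\begin{rem}
The motion does not slow down as $s$ approaches $\mathcal C$. When $r(s)$ is small, a trajectory typically winds many times on one sheet before it finds the fold. It then unwinds by exactly the same amount on the other sheet.
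\end{rem}

\section{From models to arbitrary symplectic manifolds}

\subsection{Localization}

\begin{prop}\label{prop:local}
Let $(P,d\lambda)$ be an exact symplectic manifold of dimension $D$ with symplectically trivial tangent bundle. Let $h=(H,h_2,\dots,h_a):P\to\R^a$ be a proper map with a Liouville atlas. Let $\Pi\subset\R^a$ be a bounded open box such that $h^{-1}(\partial\Pi)$ is null, and let $m\ge 5D/2$.

Then for some $\delta>0$, a neighbourhood of the closure of
$$O=h^{-1}(\Pi)\times B_\delta,\qquad B_\delta\subset\R^{2m-D},$$
embeds symplectically in $\R^{2m}$. Moreover, for any box $\Pi'\Subset\Pi$ and any $\delta'<\delta$ there is a function $K$ with compact support in $O$ which equals $H$ on the invariant set $O'=h^{-1}(\Pi')\times B_{\delta'}$ and has a Liouville atlas on $O$. This atlas is full if that of $h$ is.
\end{prop}

\begin{proof}
By Whitney's theorem there is an embedding $v:P\to\R^{2D}$. Extending $\lambda$ by zero on the normal spaces, we can write $\lambda=\sum u_i\,dv_i$. Then $(v,u):P\to T^*\R^{2D}$ is a symplectic embedding.

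Let $\nu$ be its symplectic normal bundle. Both $TP$ and $TP\oplus\nu$ are trivial, so $\nu\oplus\R^{D}$ is trivial. Hence the normal bundle of $P$ in $\R^{2m}$ is trivial as soon as $2m\geq4D+D$. The symplectic neighbourhood theorem, applied near the compact set $h^{-1}(\overline\Pi)$, gives the embedding.

Let $w$ be the coordinate on $B_\delta$, and put $K=\beta_1(h)\,\beta_2(|w|^2)\,H$ for suitable cut-off functions $\beta_1$ and $\beta_2$. This is a function of $(h,|w|^2)$. So the product of the atlas on $h^{-1}(\Pi)$ with the Darboux ball $B_\delta$ is an atlas for $K$.
\end{proof}

Let $M$ be any symplectic manifold of dimension $2m$. A \emph{copy} of $O$ in $M$ is its image under a dilation of $\R^{2m}$, by some factor $c>0$, followed by a Darboux embedding. We equip the copy with the Hamiltonian $c^2K(\cdot/c)$, whose flow is conjugate to that of $K$.

Given finitely many copies with disjoint closures, extend their Hamiltonians by zero to $M$. The resulting function has a Liouville atlas, which consists of the atlases of the copies and of Darboux balls in the complement of their closures. The boundary of $O$ is null, so this atlas is full if that of $h$ is.

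\subsection{Arbitrary subsystems}

\begin{theorem}\label{thm:universal}
Let $\varphi$ be a diffeomorphism of a closed connected manifold $N$ of dimension $d$. Let $M$ be any symplectic manifold of dimension $2m$, with $m\geq10d+25$. Then there are a compactly supported Hamiltonian $K$ on $M$, integrable almost everywhere, and an embedding $N\subset M$ such that the time-one map of $K$ preserves $N$ and restricts to $\varphi$ on it.

In addition, $K$ has a full Liouville atlas, $K$ vanishes on $N$, and $N$ lies in an embedded isotropic disc.
\end{theorem}

\begin{proof}
Embed $N$ in $\R^j$ with $j=2d+2$. Any two embeddings of $N$ in this space are isotopic. By isotopy extension, $\varphi$ is the restriction of the time-one map of a compactly supported time-dependent vector field $Z_t$ on $\R^j$.

On $Y=T^*\R^j$ consider the Hamiltonian $\beta(p)\langle p,Z_t(q)\rangle$, where $\beta$ has compact support and equals one near $0$. Its time-one map $\psi$ preserves the zero section and restricts to $\varphi$ on $N$. After conjugating by a dilation, we may assume that $N$ and the support of $\psi$ lie in the open unit ball.

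Take $W$ and $H$ from Subsection \ref{ssec:nil}. By Lemma \ref{lem:susp}, the manifold $P=W_\psi$ and the map $(H,\varrho)$ satisfy the hypotheses of Proposition \ref{prop:local}, with a full atlas and $D=4d+10$. Choose boxes $\Pi'\Subset\Pi$ containing $(0,0)$.

Consider the closed trajectory of Subsection \ref{ssec:nil}. The unit balls of the fibres over it lie in $\{H=\varrho=0\}$, and hence in $O'$. The time-one map acts on each of them as $\psi$. In one such ball, $N$ is contained in the zero section, which is an isotropic disc. Now place one copy of $O$ in $M$ and apply Lemma \ref{lem:glue}.
\end{proof}

\subsection{Chaos of almost full measure}

We use the following theorem of Katok \cite{Ka2}: \emph{there is a smooth area preserving diffeomorphism of the closed unit disc which is tangent to the identity to infinite order along the boundary and has nonzero Lyapunov exponents almost everywhere.} Extend it by the identity to a symplectomorphism $\psi$ of $\R^2$. For almost every $y$ in the disc, $\|D\psi^k(y)\|$ grows exponentially both as $k\to+\infty$ and as $k\to-\infty$.

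\begin{theorem}\label{thm:measure}
Let $M$ be a symplectic manifold of finite volume and dimension $2m\geq70$, and let $\epsilon>0$. There is a compactly supported Liouville integrable Hamiltonian on $M$ whose flow has a positive Lyapunov exponent on a set of volume at least $(1-\epsilon)\operatorname{vol}M$. It has a Liouville atlas, and for $\epsilon<1$ its entropy with respect to the Liouville measure is positive.
\end{theorem}

\begin{proof}
Put $\epsilon'=\epsilon/4$. Choose a closed nowhere dense set $\mathcal C\subset[0,1]$ of measure greater than $1-\epsilon'$, and let $W$, $h$ and $x$ be as in Section 4. By Proposition \ref{prop:fold} and Lemma \ref{lem:susp}, the manifold $P=W_\psi$ and the map $(h,\varrho)$ satisfy the hypotheses of Proposition \ref{prop:local}, with $D=14$.

Consider the compact invariant set on which $(h,\varrho)$ takes a given value with $s\in\mathcal C$ and $\varrho=0$. Identify the fibres of $P\to W$ with $\R^2$ by using representatives with $t\in[0,1)$. On this compact set the identification distorts the norms of vectors by a bounded factor. In time $T$ the flow of $H$ acts on the fibre by $\psi^{k(T)}$, where $k(T)$ differs from $x(T)-x(0)$ by at most one.

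By Proposition \ref{prop:fold}(3), the ratio $k(T)/T$ has a nonzero limit for almost every point of $\{s\in\mathcal C\}$. Hence almost every point of
$$A=\{s\in\mathcal C,\ |y|<1\}\subset P$$
has a positive Lyapunov exponent.

Choose the box $\Pi$ so that $s$ ranges over $(0,1)$ and $\varrho$ ranges over $(-1,\delta_1)$, with $\delta_1>0$ small. Replacing the coordinate $J$ by $H=J-\xi$ does not change the volume element. So the volume on $O$ is a product in which $ds$ and the area form of the fibre appear as factors. For small $\delta_1$, the set $A\times B_\delta$ therefore occupies a proportion at least $1-2\epsilon'$ of $O$.

Choose $O'$ so that it occupies a proportion at least $1-\epsilon'$ of $O$. On $O'$ the flow of $K$ is the product of the flow of $H$ and the identity. Thus $K$ has a positive exponent on a proportion at least $1-3\epsilon'$ of $O$.

The Vitali covering theorem applies to the homothetic images of $\overline O$ in Darboux charts. It gives finitely many copies of $O$ with disjoint closures which cover a proportion at least $1-\epsilon'$ of $M$. The resulting Hamiltonian has a Liouville atlas, so it is Liouville integrable by Lemma \ref{lem:glue}. It has a positive exponent on a proportion at least $1-4\epsilon'$ of $M$. The last assertion follows from Pesin's formula \cite{Pe}, which expresses the entropy of a smooth invariant measure as the integral of the sum of the positive exponents.
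\end{proof}

\begin{rem}
On a closed manifold the theorem is optimal in two respects. By Sard's theorem, almost every point at which the integrals are independent lies on a regular Liouville torus, and there all exponents vanish. So we cannot take $\epsilon=0$, and we cannot ask for integrability almost everywhere.
\end{rem}

\section{Geodesic flows: Subsystems and entropy}

We regard the geodesic flow of a Finsler metric as the Hamiltonian flow of the dual norm on the complement of the zero section.

\begin{theorem}\label{thm:finsler}
In each of the following cases there are reversible Finsler metrics on $S^{m+1}$, arbitrarily $C^\infty$-close to the round metric, with the stated property.
\begin{enumerate}
\item Let $\varphi$ be a diffeomorphism of a closed connected manifold $N$ of dimension $d$, and let $m\geq10d+25$. The geodesic flow is integrable almost everywhere, and for some $T>0$ its time-$T$ map restricts to $\varphi$ on an embedded copy of $N$ in the unit cotangent bundle.
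\item Let $\epsilon>0$ and $m\ge35$. The geodesic flow is Liouville integrable and has a positive Lyapunov exponent on a set of normalized Liouville measure at least $1-\epsilon$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F_0=|p|$ be the round norm. Its flow is a free circle action of period $2\pi$. The quotient $\mathcal G$ of $\{F_0=1\}$ is the closed symplectic $2m$-manifold of oriented great circles. The Liouville form $\lambda$ is a connection form on this circle bundle, and its curvature is the symplectic form of $\mathcal G$.

For a function $f$ on $\mathcal G$, let $\tilde f$ be its pullback, extended as a homogeneous function of degree zero. Then $\tilde f$ commutes with $F_0$, we have $\lambda(X_{\tilde f})=0$, and $F_0X_{\tilde f}$ projects to $X_f$. In particular, commuting functions have commuting lifts.

The map $p\mapsto-p$ induces a free antisymplectic involution $\tau$ of $\mathcal G$. Let $\Omega\subset\mathcal G$ be the open set where a fixed Pl\"ucker coordinate is positive. Then $\Omega$ and $\tau(\Omega)$ are disjoint, and their union has full measure.

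Apply Theorem \ref{thm:universal} in case (1), or Theorem \ref{thm:measure} with $\epsilon/2$ in case (2), to $M=\Omega$. Extend the resulting Hamiltonian $K$ to $\mathcal G$ so that $K\circ\tau=K$. Its atlas and the image of this atlas under $\tau$ form an atlas on $\mathcal G$, which is full in case (1). Let $f_1,\dots,f_m$ be the integrals given by Lemma \ref{lem:glue}.

For small $\kappa>0$ the function
$$F=F_0\,(1+\kappa\widetilde K)$$
is the dual norm of a reversible Finsler metric, and it tends to $F_0$ as $\kappa\to0$. The functions $F_0,\tilde f_1,\dots,\tilde f_m$ are commuting integrals of $F$ with the required independence. Moreover,
$$X_F=(1+\kappa\widetilde K)\,X_{F_0}+\kappa F_0X_{\widetilde K},$$
so the geodesic flow projects to the flow of $\kappa K$ on $\mathcal G$.

In case (2), a positive exponent of the projected flow gives a positive exponent of the geodesic flow. The normalized Liouville measure of $\{F=1\}$ projects to a measure with density proportional to $(1+\kappa K)^{-m-1}$. This proves (2) for small $\kappa$.

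In case (1), the submanifold $N\subset\mathcal G$ lies in an isotropic disc, over which the connection is flat. So $N$ has a horizontal lift $\widetilde N$. It is contained in the set $\{F_0=1,\ \widetilde K=0\}$, on which $F=1$.

We have $\mathcal L_{X_{\widetilde K}}\lambda=-d\widetilde K$, so the flow of $\widetilde K$ preserves the restriction of $\lambda$ to this set. Its time-one map therefore sends $\widetilde N$ to another horizontal lift of $N$, and it covers $\varphi$. Since $N$ is connected, this lift is $\widetilde N$ rotated by a constant angle $c$, which does not depend on $\kappa$.

On the same set $X_F=X_{F_0}+\kappa X_{\widetilde K}$, and the two summands commute. Choose a large $T$ with $T+c\in2\pi\Z$, and put $\kappa=1/T$. Then the time-$T$ map of $F$ preserves $\widetilde N$ and acts on it as $\varphi$.
\end{proof}

We close with two remarks on the scope of these results.

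\begin{itemize}
\item The metrics of Theorem \ref{thm:finsler} are Finsler, and we do not know whether they can be chosen Riemannian. We have not tried to optimize the dimensions.

\item On compact energy levels we include every diffeomorphism exactly, in the same sense in which \cite{BT1} includes an Anosov automorphism. A flow is included after taking its product with a rotation of the circle. Proposition \ref{prop:flow} includes every vector field exactly, but its energy levels are not compact. We do not know whether both properties can always be achieved at once.
\end{itemize}

\end{document}
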